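\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[Phase dependence of singular spectrum]{Reflectionless measures and the
phase dependence of singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We disprove the conjecture, sometimes attributed to Simon, that the singular
spectrum of an almost periodic Schr\"odinger operator is independent of the phase.
We exhibit a limit periodic operator whose eigenvalues are dense in its spectrum,
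although every operator in its hull other than its shifts is purely absolutely
continuous. There are similar examples with singular continuous spectrum, and with
a Widom set as the spectrum. All phases are controlled at once by a theorem of
Poltoratski and Remling on reflectionless measures.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about Schr\"odinger operators $H=\Delta+V$ on $\ell_2(\Z)$,
\[
(Hu)(n)=u(n+1)+u(n-1)+V(n)u(n),
\]
with a real, almost periodic potential. So the shifts of $V$ have compact closure
in $\ell_\infty(\Z)$. This closure is the \textit{hull} of $V$. We write $V_\omega$
for its elements, call $\omega$ the \textit{phase}, and put
$H_\omega=\Delta+V_\omega$.

By ergodicity, the absolutely continuous, singular continuous and point spectra
are the same for almost all phases. It is a more delicate matter to decide what is
the same for \textit{all} phases. The spectrum $\Sigma=\sigma(H_\omega)$ is
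\cite{AS}, and so is $\sigma_{ac}(H_\omega)$, by a theorem of Kotani and Last-Simon
\cite{Kot,LS}. Jitomirskaya and Simon \cite{JS} showed that $\sigma_{sc}$ and
$\sigma_{pp}$ (the closure of the set of eigenvalues) can change, but in their
examples one of these is only traded for the other. This leaves the singular
spectrum $\sigma_s=\sigma_{sc}\cup\sigma_{pp}$.

\medskip
\noindent\textbf{Conjecture.} \textit{If $V$ is almost periodic, then
$\sigma_s(H_\omega)$ does not depend on $\omega$.}
\medskip

This is recorded in the introduction of \cite{AJ}, where Avila and Jitomirskaya
note that it is sometimes attributed to Simon. It predicts in particular that if
one operator in the hull is purely absolutely continuous, then all of them are.
The prediction has been confirmed for the subcritical almost Mathieu operator
\cite{AJ,Av}, for reflectionless operators with homogeneous spectrum \cite{SY},
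and for limit periodic operators with very rapid periodic approximation (see
\cite{GS} for a recent account). As far as we know, the general question has
remained open. We will show that the answer is negative, and that $\sigma_s$ can
in fact jump from the empty set to all of $\Sigma$.

Our examples are \textit{limit periodic}: $V=\lim U_k$ uniformly, where $U_k$ has
period $p_k$ and $p_k$ divides $p_{k+1}$. As the set of phases, we can then use
the compact group
\[
\Omega=\{(\omega_k)_{k\ge 0}:\omega_k\in\Z/p_k\Z,\
\omega_{k+1}\equiv\omega_k \bmod p_k\},
\]
with $V_\omega=\lim U_k(\cdot+\omega_k)$. It contains $\Z$ as a dense subgroup, and
these phases give the shifts of $V$. When we say that the $p_k$ \textit{increase
sufficiently fast}, we mean that each $p_k$, $k\ge1$, is a multiple of $p_{k-1}$
that exceeds a threshold determined by the earlier data. For a closed set
$E\subset\R$, let
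\[
E^0=\left\{x\in E:\lim_{h\to0+}\frac{|E\cap(x-h,x+h)|}{2h}=0\right\}.
\]

\begin{Theorem}
\label{T1}
Let $U_0$ be any potential of period $p_0$, and let
\[
V=U_0+\sum_{k=1}^\infty(-1)^ke^{-\sqrt{p_{k-1}}}\,\chi_{p_k\Z}.
\]
If the $p_k$ increase sufficiently fast, then:\\
(a) $H_\omega$ is purely absolutely continuous for every
$\omega\in\Omega\setminus\Z$.\\
(b) The eigenvalues of $H$ are dense in $\Sigma$. They are exactly the points of
$\Sigma^0$, and $H$ has no singular continuous spectrum.
\end{Theorem}
Thus $\sigma_s=\Sigma$ on a single orbit, and $\sigma_s=\emptyset$ elsewhere. Since
$\sigma_{ac}$ is constant, the eigenvalues are embedded in absolutely continuous
spectrum.

\begin{Corollary}
The counterexamples to the Conjecture are dense in the set of limit periodic
potentials.
\end{Corollary}
\begin{proof}
Periodic potentials $U_0$ are dense. We may replace $p_0$ by any of its multiples,
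and $\|V-U_0\|_\infty\le2e^{-\sqrt{p_0}}$ for rapidly increasing $p_k$.
\end{proof}

One might hope to save the Conjecture by disregarding eigenvalues. The next result
rules this out.
\begin{Theorem}
\label{T2}
Let $p_0=1$, $S_1=\{0\}$, $S_{k+1}=S_k\cup(S_k+p_k)$, and
\[
V=\sum_{k=1}^\infty(-1)^ke^{-\sqrt{p_{k-1}}}\,\chi_{S_k+p_k\Z}.
\]
If the $p_k$ increase sufficiently fast, then:\\
(a) $H_\omega$ is purely absolutely continuous for all $\omega$ from a dense
$G_\delta$ set of full Haar measure.\\
(b) No $H_\omega$ has an eigenvalue.\\
(c) $\sigma_{sc}(H)=\Sigma$.
\end{Theorem}

Nor does it help to ask for a spectrum with good potential theoretic properties.
Call a compact set $E\subset\R$ a \textit{Widom set} if the Green function $\gamma$
of its complement, with pole at infinity, extends continuously by zero to $E$, and
\[
W(E)\equiv\sum_I\max_{I}\gamma<\infty;
\]
the sum is over the bounded components $I$ of $\R\setminus E$.
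\begin{Theorem}
\label{T3}
There is a limit periodic potential $V=\sum_{k\ge1}\epsilon_k\chi_{p_k\Z}$,
$\epsilon_k>0$, with the following properties:\\
(a) $\Sigma$ is a Widom set, and the Lyapunov exponent is zero everywhere on
$\Sigma$.\\
(b) $\sigma_s(H_\omega)=\{\max\Sigma\}$ if $\omega\in\Z$, and
$\sigma_s(H_\omega)=\emptyset$ otherwise.
\end{Theorem}
The operators in all three theorems are reflectionless on $\Sigma$ (see Section 2
for this notion). Sodin and Yuditskii \cite{SY} prove that such operators are
purely absolutely continuous if $\Sigma$ is homogeneous. By Theorem \ref{T3}, their
conclusion fails for Widom sets even when almost periodicity is assumed. We should
also say what is not done here: our hulls are totally disconnected, and we make no
claims about quasi-periodic potentials.

The idea behind the proofs comes from the work of Poltoratski and Remling
\cite{PR}. By perturbing the Krein function in two opposite directions, they show
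that the singular part of a measure that is reflectionless on $E$ lives where $E$
has density zero. To exclude a point, it is thus enough to find a substantial
piece of spectrum near it on \textit{some} sequence of scales, however sparse.
This is the kind of information that a lacunary construction provides, and it does
not refer to the phase. It will confine the singular parts of all the $H_\omega$ to
an explicit small set, on which we can follow the eigenfunctions by hand. Gomez
Solis \cite{GS} has also combined this theorem with periodic approximation, for
homogeneous spectra, where $\Sigma^0$ is empty.

In the other direction, \cite[Theorem 1.2]{PR} produces a reflectionless measure
with a point mass wherever $E$ is sufficiently thin; see \cite{NVY,Li} for singular
continuous components. Such results do not by themselves give almost periodic
operators. Indeed, there are Widom sets for which none of the reflectionless Jacobi
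matrices with that spectrum is almost periodic \cite{VY}. We therefore build the
potential directly. Its shape is that of the hierarchical and lacunary models of
\cite{JMS,KLS,MC}. The use of periodic approximations to create an exceptional
energy goes back at least to Johnson \cite{Joh}, and the splitting of eigenvalues
by reflection symmetry, which drives Theorem \ref{T2}, is familiar from
\cite{JMS,JS}.

Section 2 collects the tools. Section 3 analyzes one step of the construction, and
this is iterated in Section 4 to prove Theorems \ref{T1} and \ref{T2}. Theorem
\ref{T3} is proved in Section 5.

\section{Reflectionless measures and periodic operators}
Let $F$ be a Herglotz function, that is, a holomorphic self-map of the upper half
plane $\C^+$, and let $\mu$ be the measure from its Herglotz representation. The
\textit{Krein function} $\xi(x)=\pi^{-1}\arg F(x+i0)\in[0,1]$ is defined almost
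everywhere, and $\arg F$ is the Poisson integral of $\pi\xi$. We call $F$
\textit{reflectionless} on $E$ if $\xi=1/2$ almost everywhere on $E$. An operator
$H$ is called reflectionless on $E$ if all the functions
\[
g_n(z)=\langle\delta_n,(H-z)^{-1}\delta_n\rangle=\int\frac{d\mu_n(t)}{t-z}
\qquad(n\in\Z)
\]
are. Our main tool is the following case of \cite[Theorem 1.1(a)]{PR}.
\begin{Theorem}[Poltoratski-Remling]
\label{TPR}
Suppose that $F$ is reflectionless on a compact set $E$, and that $\mu$ is
supported by $E$. Then the singular part of $\mu$ satisfies
$\mu_s(\R\setminus E^0)=0$.
\end{Theorem}
Their argument is short enough to be recalled here.
\begin{proof}
We may assume that $|E|>0$. Poltoratski's theorem \cite{Pol} says that if two
Herglotz functions have the measures $f\nu$ and $\nu$, then their ratio has the
vertical limit $f(x)$ at $\nu_s$-almost every $x$. Let $F_1$ be any Herglotz
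function, with measure $\mu_1$. Two applications with $\nu=\mu+\mu_1$ show that
$F_1/F$ has a limit in $[0,\infty)$ at $\mu_s$-almost every point.

Put $G(z)=\frac14\int_E\frac{dt}{t-z}$. Since $0\le\xi\pm\chi_E/4\le1$, both $Fe^G$
and $Fe^{-G}$ are Herglotz functions. So $e^{G(x+iy)}$ has a positive, finite limit
for $\mu_s$-almost every $x$. As $0<\operatorname{Im}G<\pi/4$, this forces
$\operatorname{Im}G(x+iy)\to0$. Finally,
$\operatorname{Im}G(x+iy)\ge|E\cap(x-y,x+y)|/(8y)$.
\end{proof}

We also need some Floquet theory; see \cite[Chapter 7]{Te}. Let $L=\Delta+U$ have
period $q$. The transfer matrix $M(z)$ maps $(f(0),f(-1))^t$ to $(f(q),f(q-1))^t$
for solutions of $Lf=zf$. Denote its eigenvalues by $\rho^{\pm1}$, with
$|\rho|\ge1$. The spectrum $\sigma(L)=\{x\in\R:|\tr M(x)|\le2\}$ is the union of
$q$ \textit{bands}, which may touch. The $j$th band is the interval between the
$j$th periodic and the $j$th antiperiodic eigenvalue, and $\tr M$ maps it
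monotonically onto $[-2,2]$.

The set $\{x\in\R:|\tr M(x)|\ge2\}$ has $q+1$ components
$\Gamma_0<\dots<\Gamma_q$. If $\Gamma_j$ is a point, then all solutions there are
periodic or all are antiperiodic. Otherwise, the interior of $\Gamma_j$ is a
\textit{gap}. At an endpoint $x_0$ of a gap, $(\tr M)^2-4$ has a simple zero and
there is, up to a factor, just one periodic or antiperiodic solution $f$, the
\textit{edge solution}. We have
\begin{equation}
\label{green}
g_0=\frac{M_{12}}{\rho-\rho^{-1}},
\end{equation}
and similarly for $g_n$ after a shift. Hence $L$ is reflectionless on $\sigma(L)$.
Moreover, $M_{12}(x_0)=0$ precisely if $f(0)=0$. So if $x\to x_0$ from within the
gap, then
\begin{equation}
\label{edge}
g_n(x)\to0\ \text{ if }f(n)=0,\qquad |g_n(x)|\to\infty\ \text{ if }f(n)\ne0.
\end{equation}
Note also that $g_n$ has a positive derivative on every gap.

\section{Periodic repetition of a defect}
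In this section we fix a $q$-periodic operator $L=\Delta+U$, a set of integers $S$
with $0\in S\subset[0,2q)$, and a real number $\kappa\ne0$. For $p=mq$, let
\[
A=L+\kappa\chi_S,\qquad L'=L+\kappa\chi_{S+p\Z}.
\]
We are interested in large $p$. All statements are made for sufficiently large $p$,
the symbol $o(1)$ refers to $p\to\infty$ (in norm, for vectors and operators), and
the constants $c,C>0$ depend only on $L,q,S,\kappa$.

We have $\sigma(A)=\sigma(L)\cup\Lambda$, where
$\Lambda=\sigma(A)\setminus\sigma(L)$ is a finite, possibly empty, set of simple
eigenvalues with exponentially decaying eigenfunctions. Eigenfunctions will be
taken real and normalized. Fix $r>0$ so that each $\lambda\in\Lambda$ has distance
at least $4r$ from the rest of $\sigma(A)$.

\begin{Lemma}
\label{Lbands}
Each band of $L'$ is of one of two kinds:\\
{\rm (short)} all its points are within $e^{-cp}$ of some $\lambda\in\Lambda$;\\
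{\rm (long)} its length is at least $p^{-C}$, and all its points are within $o(1)$
of $\sigma(L)$.
\end{Lemma}
\begin{proof}
Let $T$ be the transfer matrix of $A$ across $[0,2q)$, and put $B=M^{-2}T$. This
is a polynomial matrix of determinant $1$, and the trace of the transfer matrix of
$L'$ over a period is $D=\tr(M^mB)$. Whenever $\rho\ne\pm1$, let
$P=(M-\rho^{-1})/(\rho-\rho^{-1})$ be the eigenprojection of $M$ for $\rho$, and
put $a=\tr(PB)$. Then
\begin{equation}
\label{D}
D=(\rho^m-\rho^{-m})a+\rho^{-m}\tr B.
\end{equation}

We work on a fixed compact interval that contains all the spectra. For
$x\notin\sigma(L)$, we have $a(x)=0$ if and only if $T$ maps the expanding
direction of $M$ to the contracting one, that is, if and only if $x\in\Lambda$.
Now $a$ is real analytic on each gap, and near an endpoint $x_0$ it is a
meromorphic function of $|x-x_0|^{1/2}$. So there is an $N$ with
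$|a(x)|\ge c\dist(x,\sigma(A))^N$ for $x\notin\sigma(L)$. If $x\in\sigma(L')$ and
$|\rho(x)|^m\ge2$, then $|D(x)|\le2$ and \eqref{D} give
\begin{equation}
\label{abound}
c\dist(x,\sigma(A))^N\le|a(x)|\le C|\rho(x)|^{-m}.
\end{equation}

Let $x\in\sigma(L')$. If $\dist(x,\sigma(L))\ge r$, then $|\rho(x)|\ge1+c$, and
\eqref{abound} shows that $\dist(x,\Lambda)\le e^{-cp}$. If
$\dist(x,\sigma(L))<r$, then
\[
\dist(x,\sigma(A))=\dist(x,\sigma(L))\ge c(\ln|\rho(x)|)^2,
\]
because $2\cosh\ln|\rho|=|\tr M|$ on the gaps. The right-hand side is at least
$c/m^2$ if $|\rho|^m\ge2$. Hence $|\rho(x)|^m\le Cm^{2N}$ in any event, and in
particular $x$ is within $o(1)$ of $\sigma(L)$.

A band is connected, so all its points fall under the same case. In the second
case, we differentiate $\tr(M^mB)$ and use that $\|M^j\|\le C(j+1)|\rho|^j$. This
gives $|dD/dx|\le Cm^{2N+3}$ on the band, across which $D$ changes by $4$.
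\end{proof}

Next, we identify the states that belong to the short bands. Fix
$\lambda\in\Lambda$, with eigenfunction $u$, and let $\ell=\max S$. Let $v_0$ be
the normalized restriction of $u$ to $\{n:|n-\ell/2|<p/2\}$, and
$v_j=v_0(\cdot-jp)$. These vectors have disjoint supports. Write $\Pi$ for the
orthogonal projection onto their closed span, and $Q$ for the spectral projection
of $L'$ for $[\lambda-r,\lambda+r]$.
\begin{Lemma}
\label{Lproj}
$Q=\Pi+o(1)$, and there is exactly one short band near $\lambda$.
\end{Lemma}
\begin{proof}
We have $(L'-\lambda)v_0=(A-\lambda)(v_0-u)=o(1)$, and the supports of the vectors
$(L'-\lambda)v_j$ have bounded overlap. Therefore
$\|(1-Q)\Pi\|\le r^{-1}\|(L'-\lambda)\Pi\|=o(1)$.

For the opposite direction, fix a real Lipschitz function $\varphi$ that equals $1$
on $[-1/4,1/4]$, vanishes off $[-3/4,3/4]$, and satisfies
$\sum_j\varphi^2(t-j)=1$. Put $\varphi_j(n)=\varphi(n/p-j)$ and $u_j=u(\cdot-jp)$.
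On vectors of the form $\varphi_j\psi$, the operator $L'$ acts like the shift of
$A$ by $jp$. So
\[
16r^2\left(\|\varphi_j\psi\|^2-|\langle u_j,\varphi_j\psi\rangle|^2\right)
\le\|(L'-\lambda)\varphi_j\psi\|^2.
\]
Let $\psi=Q\psi$ be a unit vector, and sum over $j$. The right-hand sides add up to
at most $2\|(L'-\lambda)\psi\|^2+Cp^{-2}$, which is $o(1)$ by Lemma \ref{Lbands}.
Since $\varphi_ju_j-v_j=o(1)$, again with bounded overlap, we obtain
$1-\|\Pi\psi\|^2=o(1)$, uniformly in $\psi$. Thus $(1-\Pi)Q=o(1)$, and the first
claim follows.

Both projections commute with the shift by $p$, and $\|Q-\Pi\|<1$, so their Floquet
fibers have the same rank. For $\Pi$ this rank is $1$, and for $Q$ it is the number
of short bands near $\lambda$.
\end{proof}

We now introduce the next defect. Let $\eta\le e^{-cp}$ be the largest distance of
a point of a short band from $\Lambda$ (and $\eta=0$ if $\Lambda=\emptyset$).
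Suppose that $\epsilon=\epsilon(p)>0$ satisfies
\begin{equation}
\label{eps}
\epsilon\le e^{-\sqrt p},\qquad \eta/\epsilon\to0.
\end{equation}
For example, $\epsilon=e^{-\sqrt p}$ will do. So $\epsilon$ is large compared with
the short bands and small compared with the long ones. Fix a sign $s=\pm1$, and put
\[
A'=L'+s\epsilon\chi_{S'},\qquad\Lambda'=\sigma(A')\setminus\sigma(L').
\]
We consider two situations.

\smallskip
\noindent\textit{Case I:} $S=S'=\{0\}$.

\noindent\textit{Case II:} $S'=S\cup(S+p)$, and $U$, $S$ are invariant under
$n\mapsto\ell-n$.
\smallskip

In Case II, $L'$ and $S'$ are invariant under the reflection
$R:n\mapsto\ell+p-n$, and $\ell+p=\max S'$, so the symmetry assumption reproduces
itself.

If $\|\psi\|=1$ and $\|(L'-\lambda)\psi\|\le5\epsilon$, then
$\|(1-Q)\psi\|\le5\epsilon/r$. By Lemma \ref{Lproj}, we thus have, uniformly in
such $\psi$,
\begin{equation}
\label{quasi}
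\psi=\sum_j\langle v_j,\psi\rangle v_j+o(1).
\end{equation}

\begin{Lemma}
\label{Lsucc}
Let $\lambda\in\Lambda$, with eigenfunction $u$.\\
(a) In Case I, there is exactly one $\lambda'\in\Lambda'$ with
$|\lambda'-\lambda|\le4\epsilon$. In fact $|\lambda'-\lambda|\le3\epsilon/2$, and
$\lambda'$ has an eigenfunction $u'=u+o(1)$.\\
(b) In Case II, there are two distinct points $\lambda'_\pm\in\Lambda'$ with
$|\lambda'_\pm-\lambda|\le3\epsilon/2$ and with eigenfunctions that satisfy
$u=2^{-1/2}(u'_++u'_-)+o(1)$.\\
(c) In Case II, the eigenfunction $u'$ of any $\lambda'\in\Lambda'$ with
$|\lambda'-\lambda|\le4\epsilon$ satisfies
$\|u'\|_\infty\le2^{-1/2}\|u\|_\infty+o(1)$, uniformly in $\lambda'$.
\end{Lemma}
The points from (a) and (b) will be called the \textit{successors} of $\lambda$.
\begin{proof}
Let $\beta=\|\chi_Su\|^2\le1$. Then $\beta>0$, since $u$ is not an eigenfunction
of $L$. Let $F$ be the projection onto the span of $v_0$ in Case I, and of
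$v_0,v_1$ in Case II. Then $\Pi\chi_{S'}\Pi=\beta F+o(1)$. Consider
\[
K=\epsilon^{-1}(A'-\lambda)=\epsilon^{-1}(L'-\lambda)+s\chi_{S'},
\]
and write $K-i$ as a block matrix with respect to $Q$ and $1-Q$. By \eqref{eps},
the first diagonal block is $sQ\chi_{S'}Q-i+o(1)$. The off-diagonal blocks are
bounded, and the second diagonal block has an inverse of norm $O(\epsilon)$. The
Schur complement formula and Lemma \ref{Lproj} yield
\[
(K-i)^{-1}=\frac{1}{s\beta-i}\,F+i(\Pi-F)+o(1).
\]
Compare the Riesz projections of both sides near $(s\beta-i)^{-1}$. It follows that
$A'$ has a spectral projection $F'=F+o(1)$ that belongs to eigenvalues of the form
$\lambda+\epsilon(s\beta+o(1))$. By Lemma \ref{Lbands} and \eqref{eps}, these are
not in $\sigma(L')$.

(a) Only uniqueness remains to be shown. The points of $\Lambda'$ are the solutions
of $g(x)=-s/\epsilon$, where $g(x)=\int\frac{d\mu(t)}{t-x}$ is the function $g_0$
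of $L'$. For $|x-\lambda|\le r$, we make only a bounded error by restricting this
integral to the single short band near $\lambda$. The restricted integral has
opposite signs on the two sides of that band. So solutions can occur on one side
only, and $g$ is strictly increasing there.

(b) Since $\lambda$ is simple, $u$ is even or odd about $\ell/2$, and hence
$Rv_j=\pm v_{1-j}$. Both $F$ and $F'$ commute with $R$. By restricting to the even
and odd subspaces, we find eigenfunctions $u'_\pm=2^{-1/2}(v_0\pm v_1)+o(1)$ of
$A'$. Their eigenvalues differ because all eigenvalues of $A'$ are simple.

(c) We may apply \eqref{quasi} to $u'$. This function is even or odd under $R$, so
$|\langle v_j,u'\rangle|=|\langle v_{1-j},u'\rangle|$, and these numbers are
therefore at most $2^{-1/2}$.
\end{proof}

So old eigenvalues survive. To locate new ones, we view $L(t)=L+t\chi_{S+p\Z}$ as
a $p$-periodic operator for all $t\in\R$, and consider its sets $\Gamma_j(t)$,
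$0\le j\le p$. Their finite endpoints are ordered periodic or antiperiodic
eigenvalues, so they are continuous, non-decreasing functions of $t$. We will use
the following observation twice.
\begin{quote}
$(*)$ \textit{If a non-trivial $p$-periodic or $p$-antiperiodic solution of
$L(t_0)f=xf$ vanishes on $S$, then there is a $j$ such that $x\in\Gamma_j(t)$ for
all $t$.}
\end{quote}
Indeed, $f$ then solves $L(t)f=xf$ for all $t$, so the finitely many disjoint closed
sets $\{t:x\in\Gamma_j(t)\}$ cover $\R$.

\begin{Lemma}
\label{Ldense}
If $s\kappa<0$, then $\max_{x\in\sigma(L)}\dist(x,\Lambda')=o(1)$.
\end{Lemma}
\begin{proof}
The polynomial matrix $BM-MB$ is not identically zero. Otherwise $T(z)$ would
preserve the contracting direction of $M(z)$ for $z\in\C^+$. The restrictions of
$A$ and $L$ to $\{0,1,\ldots\}$ would then have the same $m$ function and hence the
same potential.

By compactness, it is thus enough to show that $\Lambda'$ meets $I$ for large $p$
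whenever $I$ is a non-degenerate compact interval on which $|\tr M|<2$ and
$BM\ne MB$. On $I$, we write $\rho=e^{i\phi}$, with $\phi$ smooth and strictly
monotone. In a basis $e,\overline e$ of eigenvectors of $M$, the real matrix $B$
takes the form
$\left(\begin{smallmatrix}a&\overline b\\ b&\overline a\end{smallmatrix}\right)$.
Here $b\ne0$, so $|a|^2=1+|b|^2>1$, and
\begin{equation}
\label{cos}
D=2|a|\cos(m\phi+\arg a).
\end{equation}
For large $m$, there is a point with $|D|=2|a|$ between two zeros of $D$ in $I$.
Since $|dD/dx|\le C_Ip$, the operator $L'$ has a gap $(x_-,x_+)\subset I$ of length
at least $c_I/p$.

Suppose that $\kappa>0$, $s=-1$; in the other case, the roles of $x_\pm$ are
interchanged. We claim that the edge solution at $x_+$ does not vanish identically
on $S$. Write $[x_-,x_+]=\Gamma_j(\kappa)$. If the claim were false, then
$x_+\in\Gamma_j(0)$ by $(*)$. As $x_+$ is an interior point of $\sigma(L)$, this
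means that $\Gamma_j(0)=\{x_+\}$. But the left endpoint of $\Gamma_j(t)$ is
non-decreasing, so $x_-\ge x_+$, which is absurd.

Since $S\subset S'$, \eqref{edge} now shows that the largest eigenvalue of the
finite matrix $\chi_{S'}(L'-x)^{-1}\chi_{S'}$ tends to $+\infty$ as $x$ increases
to $x_+$. At the midpoint of the gap, it is at most $2p/c_I<1/\epsilon$. So it
equals $1/\epsilon$ at some $x$ in the gap. If $w$ is a corresponding eigenvector,
then $\psi=(L'-x)^{-1}w$ solves $A'\psi=x\psi$.
\end{proof}

\section{The singular spectrum along the hull}
We treat Theorems \ref{T1} and \ref{T2} together for as long as possible. Let
$S_k=\{0\}$ in the first case and $U_0=0$ in the second. Put $s_k=(-1)^k$,
$\epsilon_k=e^{-\sqrt{p_{k-1}}}$, and
\begin{gather*}
U_k=U_{k-1}+s_k\epsilon_k\chi_{S_k+p_k\Z},\qquad L_k=\Delta+U_k,\qquad
\Sigma_k=\sigma(L_k),\\
A_k=L_{k-1}+s_k\epsilon_k\chi_{S_k},\qquad
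\Lambda_k=\sigma(A_k)\setminus\Sigma_{k-1}.
\end{gather*}
Write $u_{k,\lambda}$ for the eigenfunction of $A_k$ at $\lambda\in\Lambda_k$, and
let $\tau_k=2^{-k}/(1+\#\Lambda_k)$.

The order of the choices matters: $A_k$ and $\tau_k$ are already determined by
$p_0,\ldots,p_{k-1}$. We may therefore apply Section 3 with $q=p_{k-1}$, $p=p_k$,
$\epsilon=\epsilon_{k+1}$ and
\[
(L,A,L',A')=(L_{k-1},A_k,L_k,A_{k+1}).
\]
We are in Case I for Theorem \ref{T1} and in Case II for Theorem \ref{T2}. All
sufficiently large multiples $p_k$ of $p_{k-1}$ have the following properties.
\begin{itemize}
\item[(i)] $p_k\ge2p_{k-1}$, $\epsilon_{k+1}\le\epsilon_k/10$,
$\epsilon_{k+1}^{1/2}\le2^{-k-4}$, $p_k\epsilon_{k+1}\le2^{-k}$, and the points of
$\Lambda_k$ are at least $10\epsilon_{k+1}$ apart.
\item[(ii)] Each band of $L_k$ either has length at least $\epsilon_{k+1}^{1/2}$
or lies within $\epsilon_{k+1}$ of $\Lambda_k$ (by Lemma \ref{Lbands}).
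\item[(iii)] Let $\lambda\in\Lambda_k$. Then $|u_{k,\lambda}(n)|\le\tau_k$ for
$|n|\ge\sqrt{p_k}/2$. If $\|\psi\|=1$ and
$\|(L_k-\lambda)\psi\|\le5\epsilon_{k+1}$, then (by \eqref{quasi})
\[
|\psi(n)|\le\max_{j\in\Z}|u_{k,\lambda}(n+jp_k)|+\tau_k\qquad(n\in\Z).
\]
\item[(iv)] Lemma \ref{Lsucc} holds with all error terms bounded by $\tau_k$.
\item[(v)] Each point of $\Sigma_{k-1}$ is within $\tau_k$ of $\Lambda_{k+1}$ (by
Lemma \ref{Ldense}).
\end{itemize}
We assume (i)--(v) for all $k\ge1$. Then $S_k\subset[0,2p_{k-1})$, as required, and
\begin{equation}
\label{approx}
\|V_\omega-U_k(\cdot+\omega_k)\|_\infty\le2\epsilon_{k+1},\qquad\|H-A_k\|\to0.
\end{equation}
In particular, the Hausdorff distance between $\Sigma$ and $\Sigma_k$ is at most
$2\epsilon_{k+1}$. Define
\[
\mathcal E=\{x\in\R:\dist(x,\Lambda_k)\le3\epsilon_{k+1}
\text{ for all large }k\},
\]
and let $\mu_{\omega,n}$ be the spectral measure of $H_\omega$ and $\delta_n$. The
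following statement is the central step.
\begin{Proposition}
\label{Pthin}
Every $H_\omega$ is reflectionless on $\Sigma$. The singular part of every
$\mu_{\omega,n}$ is supported by $\Sigma^0$, and $\Sigma^0\subset\mathcal E$.
\end{Proposition}
\begin{proof}
Regard both $L_k$ and $L_{k+1}$ as $p_{k+1}$-periodic. The matrices of their
periodic problems differ by a semidefinite matrix whose trace has absolute value
$\epsilon_{k+1}\#S_{k+1}\le2^k\epsilon_{k+1}$. So the ordered eigenvalues all move
in the same direction, by this amount in total. The same holds for the antiperiodic
problems. Consequently,
\begin{equation}
\label{symdiff}
|\Sigma_k\triangle\Sigma_{k+1}|\le2^{k+1}\epsilon_{k+1},
\end{equation}
no matter how large $p_{k+1}$ is. By (i), the sets
$E_k=\bigcap_{j\ge k}\Sigma_j\subset\Sigma$ satisfy
\begin{equation}
\label{loss}
|\Sigma_k\setminus E_k|\le2^{k+2}\epsilon_{k+1}\le\tfrac14\epsilon_{k+1}^{1/2}.
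\end{equation}
Since also $|\Sigma\setminus\Sigma_k|\le4p_k\epsilon_{k+1}$, we have
$|\Sigma\setminus E_k|\to0$.

Fix $\omega$ and $n$. The functions $g_n$ of the periodic operators
$\Delta+U_j(\cdot+\omega_j)$ converge on $\C^+$ to that of $H_\omega$. The Poisson
kernels span a dense subspace of $L_1(\R)$, so the Krein functions converge in the
weak $*$ topology of $L_\infty(\R)$. They equal $1/2$ almost everywhere on $E_k$
once $j\ge k$, and this passes to the limit. Hence $H_\omega$ is reflectionless on
$\Sigma$, and Theorem \ref{TPR} gives the claim on the singular parts.

Finally, let $x\in\Sigma\setminus\mathcal E$. For infinitely many $k$, there is a
$y\in\Sigma_k$ with $|x-y|\le2\epsilon_{k+1}$ and
$\dist(y,\Lambda_k)>\epsilon_{k+1}$. Put $h=\epsilon_{k+1}^{1/2}$. By (ii), the set
$\Sigma_k\cap(x-2h,x+2h)$ contains an interval of length $h$. By \eqref{loss},
$|\Sigma\cap(x-2h,x+2h)|\ge3h/4$. So $x\notin\Sigma^0$.
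\end{proof}

It remains to find out which phases give weight to $\mathcal E$. For
$\lambda\in\Lambda_k$, let
$I_{k,\lambda}=[\lambda-3\epsilon_{k+1},\lambda+3\epsilon_{k+1}]$. The number
$\mu_{\omega,n}(I_{k,\lambda})^{1/2}$ is the supremum of $|\psi(n)|$ over the unit
ball of the spectral subspace of $H_\omega$ for $I_{k,\lambda}$. By
\eqref{approx}, we can apply (iii) to $\psi(\cdot-\omega_k)$ for the unit vectors
$\psi$ of this subspace. Therefore
\begin{equation}
\label{mass}
\mu_{\omega,n}(I_{k,\lambda})^{1/2}\le
\max\{|u_{k,\lambda}(j)|:|j|\ge d_k(\omega)-|n|\}+\tau_k,
\end{equation}
where $d_k(\omega)=\min\{|j|:j\equiv\omega_k\bmod p_k\}$.

If $x\in\mathcal E$, then there are $\lambda_k\in\Lambda_k$ with
$x\in I_{k,\lambda_k}$ for all large $k$, and
\begin{equation}
\label{chain}
|\lambda_{k+1}-\lambda_k|\le4\epsilon_{k+1}.
\end{equation}
We also note that all iterated successors of a point $\lambda\in\Lambda_k$ stay
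within $\frac32\sum_{j>k}\epsilon_j\le2\epsilon_{k+1}$ of $\lambda$.

\begin{proof}[Proof of Theorem \ref{T1}]
(b) Start from any $\lambda_k\in\Lambda_k$, and let $\lambda_{j+1}$ be the
successor of $\lambda_j$ for $j\ge k$. These points converge to some
$x\in\mathcal E$ with $|x-\lambda_k|\le2\epsilon_{k+1}$. By (iv), the
eigenfunctions $u_{j,\lambda_j}$, with suitable signs, converge in norm to a unit
vector $w$, and $Hw=xw$ by \eqref{approx}. Because of (v), the eigenvalues obtained
in this way are dense in $\Sigma$.

Conversely, \eqref{chain} and the uniqueness statement of Lemma \ref{Lsucc}(a) show
that every $x\in\mathcal E$ is such a limit. So $\mathcal E$ is countable and
consists of eigenvalues of $H$. Proposition \ref{Pthin} now implies that no
$H_\omega$ has singular continuous spectrum, and that $\mathcal E=\Sigma^0$ is the
set of all eigenvalues of $H$.

(a) Let $\omega\notin\Z$. The residue classes $\omega_k+p_k\Z$ are nested and have
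empty intersection, so $d_k(\omega)\to\infty$. Let $x\in\mathcal E$. As we just saw,
$u_{k,\lambda_k}$ converges in $\ell_2$. The right-hand side of \eqref{mass} with
$\lambda=\lambda_k$ thus tends to zero, and $\mu_{\omega,n}(\{x\})=0$. Hence
$\mu_{\omega,n}(\mathcal E)=0$ for all $n$, and Proposition \ref{Pthin} finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Consider the phases with $d_k(\omega)\ge\sqrt{p_k}$ for infinitely many $k$.
They form a $G_\delta$ set. It has full measure, and is therefore dense, because
the inequality fails with probability at most $3/\sqrt{p_k}$. Fix such an $\omega$
and $n\in\Z$. By \eqref{mass} and (iii), we have for infinitely many $k$ that
\[
\sum_{\lambda\in\Lambda_k}\mu_{\omega,n}(I_{k,\lambda})
\le4\tau_k^2\,\#\Lambda_k\le4^{1-k}.
\]
So $\mu_{\omega,n}(\mathcal E)=0$ by Fatou's Lemma, and $H_\omega$ is purely
absolutely continuous by Proposition \ref{Pthin}.

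(b) An eigenvalue $x$ would have to lie in $\mathcal E$. By \eqref{chain} and Lemma
\ref{Lsucc}(c),
\[
\|u_{k+1,\lambda_{k+1}}\|_\infty\le2^{-1/2}\|u_{k,\lambda_k}\|_\infty+2^{-k}
\]
for large $k$. These norms therefore tend to zero, and \eqref{mass} shows that
$\mu_{\omega,n}(\{x\})=0$ for all $\omega$ and $n$.

(c) Fix $\lambda\in\Lambda_k$. Let $\mathcal D_k=\{\lambda\}$, and let
$\mathcal D_{j+1}\subset\Lambda_{j+1}$ consist of the successors of the points of
$\mathcal D_j$. By (i), different points have different successors, so
$\#\mathcal D_j=2^{j-k}$. Choose the signs of the eigenfunctions as in Lemma
\ref{Lsucc}(b), and form the unit vectors
\[
w_j=2^{-(j-k)/2}\sum_{t\in\mathcal D_j}u_{j,t}.
\]
By (iv), $\|w_{j+1}-w_j\|\le\tau_j\,\#\Lambda_j\le2^{-j}$, so $w_j$ converges to a
unit vector $w$. The spectral measure of $A_j$ and $w_j$ is the uniform
distribution on $\mathcal D_j$. By \eqref{approx}, these measures converge weakly
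to the spectral measure $\nu$ of $H$ and $w$.

For fixed $j$, the intervals $[t-2\epsilon_{j+1},t+2\epsilon_{j+1}]$,
$t\in\mathcal D_j$, are disjoint, and each contains all iterated successors of its
center. So each has $\nu$-measure $2^{k-j}$, and together they support $\nu$. Their
total length tends to zero as $j\to\infty$. Hence $\nu$ is a singular continuous
probability measure, and it is supported within $2\epsilon_{k+1}$ of $\lambda$. Now
(v) gives $\sigma_{sc}(H)=\Sigma$.
\end{proof}

\section{Lyapunov exponents and Widom's condition}
We run the construction once more, in Case I, with $U_0=0$, $p_0=1$,
$\epsilon_1=1$. This time all signs are $s_k=1$, and $\epsilon_{k+1}$ will be only
slightly larger than the short band. Let $\gamma_k$ be the Lyapunov exponent of
$L_k$. Recall that $\gamma_k$ is the Green function of the complement of
$\Sigma_k$, and that the density of states measure of $L_k$ is the equilibrium
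measure of $\Sigma_k$; see, for example, \cite{Sim}. At step $k$, in the notation
of Section 3, we have $\gamma_{k-1}=q^{-1}\ln|\rho|$, and
$\gamma_k=p^{-1}\arccosh(|D|/2)$ on $\R\setminus\Sigma_k$.

With positive defects, no new eigenvalues appear.
\begin{Lemma}
\label{Lkrein}
For any choice of the $\epsilon_j>0$, the function $g_0$ of $L_k$ has the Krein
function $\frac12\chi_{\Sigma_k}+\chi_{(\max\Sigma_k,\infty)}$. The set
$\Lambda_{k+1}$ consists of a single point $\lambda_{k+1}>\max\Sigma_k$.
\end{Lemma}
\begin{proof}
We claim that the edge solution at the left endpoint of each bounded gap of $L_k$
vanishes at $0$. This is vacuous for $k=0$. Assume it for $L=L_{k-1}$, and let
$x_j=\min\Gamma_j(0)$, $1\le j<p$. At each $x_j$ there is a periodic or
antiperiodic solution that vanishes at $0$; this is automatic if $\Gamma_j(0)$ is a
point. By $(*)$ and monotonicity,
\begin{equation}
\label{left}
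\min\Gamma_j(\kappa)=x_j,
\end{equation}
and the claim follows for $L_k$.

By \eqref{edge}, $g_0$ is thus positive on all bounded gaps. It is also positive to
the left of the spectrum. To the right, it increases from $-\infty$ to $0$, since
the edge solution at $\max\Sigma_k$ is positive. This identifies the Krein
function, as well as the solutions of $g_0=-1/\epsilon_{k+1}$.
\end{proof}

Put $t_k=\gamma_{k-1}(\lambda_k)$, which is known before $p_k$ is chosen, and define
\[
\epsilon_{k+1}=p_ke^{-t_kp_k}=p\,|\rho(\lambda_k)|^{-m}.
\]
\begin{Lemma}
\label{Lwidom}
This choice satisfies \eqref{eps}. Moreover, as $p_k\to\infty$,
\begin{gather*}
t_{k+1}=o(1),\qquad\sup_{\C}|\gamma_k-\gamma_{k-1}|\le t_k+o(1),\\
W(\Sigma_k)\le W(\Sigma_{k-1})+2t_k+\sqrt{2t_k}+o(1).
\end{gather*}
\end{Lemma}
\begin{proof}
Write $\lambda=\lambda_k$. In Case I, we have
$B=\left(\begin{smallmatrix}1&0\\ \kappa&1\end{smallmatrix}\right)$, so
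$a=1+\kappa g_0$ by \eqref{green}, where $g_0$ refers to $L$. In particular, the
zero of $a$ at $\lambda$ is simple. If $x$ is exponentially close to $\lambda$,
then $|\rho(x)/\rho(\lambda)|^m\to1$. The second inequality of \eqref{abound} thus
gives $\eta\le C|\rho(\lambda)|^{-m}=C\epsilon/p$, and \eqref{eps} follows. Next,
$|\lambda_{k+1}-\lambda|\le3\epsilon/2$ by Lemma \ref{Lsucc}, so
$|D(\lambda_{k+1})|\le Cp$ by \eqref{D}. Hence $t_{k+1}\le p^{-1}\ln(Cp)$.

On $\Sigma_{k-1}$, we have $|D|=|\tr(M^mB)|\le Cp$, too. On $\Sigma_k$, we have
$\gamma_{k-1}\le t_k+o(1)$ by Lemma \ref{Lbands}. The maximum principle now shows
that, on all of $\C$,
\begin{equation}
\label{compare}
-t_k-o(1)\le\gamma_k-\gamma_{k-1}\le p^{-1}\ln(Cp).
\end{equation}

To estimate $W(\Sigma_k)$, let $N$ be the integrated density of states of $L$, so
that $N(x_j)=j/p$. The function $a$ is holomorphic off $\sigma(L)$, it equals $1$
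at infinity, and $\lambda$ is its only zero. On $\sigma(L)$, it satisfies $|a|\ge1$
and has at worst inverse square root singularities at finitely many points. By
Jensen's formula, $\int\ln|a|\,dN=t_k$. Since $\arccosh e^t\le t+\sqrt{2t}$, we
obtain
\begin{equation}
\label{jensen}
\int\arccosh|a|\,dN\le t_k+\sqrt{2t_k}.
\end{equation}

By \eqref{left}, $\Gamma_j(\kappa)\subset[x_j,x_{j+1}]$ for $1\le j<p$, if we set
$x_p=\max\Sigma_k$. Suppose first that neither $j$ nor $j+1$ is a multiple of $m$.
Then $|\tr M|<2$ on $[x_j,x_{j+1}]$, and by \eqref{cos}, the contribution of
$\Gamma_j(\kappa)$ to $W(\Sigma_k)$ is at most
\[
\frac1p\max_{[x_j,x_{j+1}]}\arccosh|a|.
\]
As a function of $N$, the integrand of \eqref{jensen} is continuous except for at
worst logarithmic singularities at the multiples of $1/q$. Our intervals have
length $1/p$ in this variable and distance at least $1/p$ from these points. So the
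sum of the displayed terms converges to the integral in \eqref{jensen}, by
dominated convergence.

There are at most $2q$ other values of $j$, and for these we use the upper bound
from \eqref{compare}. If $j<p-1$, then $[x_j,x_{j+1}]$ consists of $\Gamma_j(0)$ and
a piece of $\sigma(L)$. On $[x_{p-1},x_p]$, we have $\gamma_{k-1}\le t_k+o(1)$.
Together, these values of $j$ contribute at most $W(\Sigma_{k-1})+t_k+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $p_k$ so large that (i)--(iv) hold and that the terms $o(1)$ in Lemma
\ref{Lwidom} are at most $4^{-k}$.

(a) The $\gamma_k$ converge uniformly on $\C$. The limit $\gamma$ is continuous and
subharmonic, vanishes on $\Sigma$, is harmonic elsewhere, and equals $\ln|z|+O(1)$
at infinity. So it is the Green function of the complement of $\Sigma$. It is also
the Lyapunov exponent of $H$: the two subharmonic functions agree off $\R$, by the
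Thouless formula and the weak convergence of the density of states measures, and
hence they agree everywhere. Finitely many points from different bounded gaps of
$\Sigma$ lie in different bounded gaps of $\Sigma_k$ for large $k$. Therefore
$W(\Sigma)\le\liminf W(\Sigma_k)<\infty$.

(b) Property (v) entered the proofs of Proposition \ref{Pthin} and Theorem
\ref{T1} only to show that the eigenvalues are dense. Everything else applies
here, and $\mathcal E$ now consists of the single point $\lim\lambda_k=\max\Sigma$.
\end{proof}

This example leads back to our starting point. By Lemma \ref{Lkrein} and
\eqref{symdiff}, the function $g_0$ of $H$ has the Krein function
\[
\xi=\tfrac12\chi_\Sigma+\chi_{(x,\infty)},\qquad x=\max\Sigma.
\]
This is exactly the function that Poltoratski and Remling use in the proof of
\cite[Theorem 1.2]{PR} to place a point mass at $x$. For our set $\Sigma$, their
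measure is thus a spectral measure of an almost periodic Schr\"odinger operator.

\end{document}
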